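\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\f{\varphi}\def\e{\varepsilon}\def\a{\alpha}\def\b{\beta}\def\d{\delta}
\def\L{\Lambda}\def\ZZ{\mathcal Z}\def\GG{\mathcal G}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\E{\mathbb E}
\def\Var{\operatorname{Var}}\def\dv{\operatorname{div}}

\begin{document}
\title{Kosterlitz-Thouless Transition Line and Finite-Size Pressure\\
of the Two Dimensional Coulomb Gas at Every Activity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the partition function of the two dimensional lattice Coulomb Gas on a torus up to a factor $1+o(1)$, at every temperature and every activity. The constant term jumps along one curve, the Kosterlitz-Thouless line. This curve continues to all activities the line constructed by Falco, and the effective inverse temperature on it is exactly $8\pi$.
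\end{abstract}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
When two opposite charges in the plane are pulled apart, their energy and their entropy both grow like the logarithm of the distance. Berezinskii \cite{Be} and Kosterlitz and Thouless \cite{KT} saw in this competition the mechanism of a phase transition. For the Coulomb Gas with activity $z$ and inverse temperature $\b$, their theory predicts a single curve, the \emph{KT line}, separating a plasma phase from a dipole phase. In the dipole phase, distant test charges interact as they would in vacuum at an effective inverse temperature $\a^2$. On the KT line one should have $\a^2=8\pi$, whatever the activity \cite{Ko,NK}.

A second prediction concerns finite volumes. Forrester \cite{Fo1,Fo2} and Jancovici, Manificat and Pisani \cite{JMP} argued that the free energy of a conducting Coulomb system has a universal finite-size correction, opposite to that of the massless free field. The argument relies on screening, so the correction should disappear in the dipole phase.

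On the rigorous side, Fr\"ohlich and Park \cite{FP} constructed the thermodynamic limit. Fr\"ohlich and Spencer \cite{FS} proved that the dipole phase exists, and Yang \cite{Ya} proved screening for small $\b$. The region $\b>8\pi$ at small activity was treated in \cite{MK,DH}. Falco \cite{F1} then constructed, for small $|z|$, a curve $\b=\Sigma(z)$ on which the Renormalization Group (RG) flow converges to the free field with $\a^2=8\pi$. His main theorem is the existence of the pressure on that curve, and he points out that it does not characterize the curve through the pressure. Correlations on the curve are computed in \cite{F2}.

More is known for the discrete Gaussian model, which is the limit $z=\infty$. Its scaling limit at high temperature was found in \cite{BPR}, and the sharpness of its transition in \cite{La}. The recent preprint \cite{OA} proves a Gaussian limit in its whole rough phase and, by an entry into the RG domain, the value $8\pi$ at the threshold.

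In this paper we remove the smallness of $z$ from the theorem of \cite{F1}, and we replace the existence of the pressure by the exact asymptotics of the partition function, on the line and on both sides of it. This identifies the KT line in terms of the pressure alone.

The closest earlier work, besides \cite{F1}, is \cite{OA}. The definition of $\a^2$ through free boxes, the alternative between $\a=0$ and $\a^2\ge8\pi$, and the use of explorations to pass to pinned domains all appear there for the discrete Gaussian model. We prove the versions needed at finite activity and regard them as tools. Our proof of the value $8\pi$ uses no RG expansion. It is a compactness iteration in the spirit of Avellaneda and Lin \cite{AL}. We do not obtain rates of convergence, nor the logarithmic corrections that \cite{F2} gives at small activity.

\section{Definitions and Results}
Let $\L$ be the discrete torus with sides $N$ and $M$, and let $W_\L$ be the inverse of the lattice Laplacian $-\Delta_\L$ on functions of mean zero. The Grand Canonical partition function is
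\begin{equation}
Z_\L(\b,z)=\sum_{n\ge0}\frac{z^n}{n!}\sum_{x_1,\dots,x_n\in\L}\ \sum_{\substack{\sigma_i=\pm1\\ \sum_i\sigma_i=0}}
\exp\Big\{-\frac\b2\sum_{i,j}\sigma_i\sigma_jW_\L(x_i-x_j)\Big\}.
\end{equation}
This is the model of \cite{F1}. The limit $\L\to\infty$ means $N,M\to\infty$ with $M/N\to\tau\in(0,\infty)$. The pressure is $p(\b,z)=\lim(\b|\L|)^{-1}\ln Z_\L$. With $\eta$ the Dedekind function, set
\[
\vartheta(\tau)=\sqrt\tau\,\eta(i\tau)^2=\sqrt\tau\,e^{-\pi\tau/6}\prod_{k\ge1}(1-e^{-2\pi k\tau})^2=\vartheta(1/\tau).
\]

\begin{theorem}\label{main}
There exist a continuous, even, bounded function $\Sigma(z)$ on $\R$, non-decreasing in $|z|$ and with $\Sigma(0)=8\pi$, and a continuous function $\a^2(\b,z)$ on $\{\b\ge\Sigma(z)\}$, strictly increasing in $\b$, such that for every $z\ne0$ and every $\b>0$
\begin{equation}\label{asym}
\lim_{\L\to\infty}Z_\L(\b,z)\,e^{-\b p(\b,z)|\L|}=
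\begin{cases}
\sqrt{\b/2\pi}\;\vartheta(\tau)&\text{if }\b<\Sigma(z),\\[2pt]
\sqrt{\b/\a^2(\b,z)}&\text{if }\b\ge\Sigma(z),
\end{cases}
\end{equation}
and
\begin{equation}\label{jump}
\a^2(\Sigma(z),z)=8\pi .
\end{equation}
For small $|z|$, $\Sigma(z)$ is the curve of \cite{F1}.
\end{theorem}

\noindent\textbf{Remark.} On square tori, $\b$ divided by the square of the limit \eqref{asym} equals $2\pi/\eta(i)^4\approx18.04$ for $\b<\Sigma(z)$. It equals $8\pi\approx25.13$ on the line, and is larger beyond it. So the KT line is exactly the set where
\[
\ln Z_\L=\b p|\L|+\tfrac12\ln(\b/8\pi)+o(1).
\]
We shall see that, for $\b\ge\Sigma(z)$, the sine-Gordon field converges to the free field of covariance $\a^2(-\Delta)^{-1}$. Thus $\b/\a^2$ is the dielectric constant, and \eqref{jump} is its universal jump.

\section{Strategy of the Proof}
Since $Z_\L$ is even in $z$, we take $z\ge0$. For a finite graph $\L$ let
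\[
\ZZ_\L(\b,z)=\int\exp\Big\{-\frac1{2\b}\sum_e(\nabla_e\f)^2+2z\sum_x\cos\f_x\Big\}\,d\f ,
\]
where $\f\in\R^\L$ is taken modulo the shift by $2\pi$ of each connected component. Let $\mu_\L$ be the corresponding probability measure. We call it \emph{free} if $\L$ is an induced subgraph of $\Z^2$. On the torus, expanding in $z$ gives $Z_\L=\ZZ_\L(\b,z)/\ZZ_\L(\b,0)$.

The product of the non-zero eigenvalues of $-\Delta_\L$ is $e^{c|\L|}M^2\eta(i\tau)^4(1+o(1))$ for a constant $c$ \cite{DD,CJK}. Hence
\begin{equation}\label{gauss}
\ZZ_\L(\b,0)=e^{f_0(\b)|\L|}\,\frac{\sqrt{2\pi/\b}}{\vartheta(\tau)}\,(1+o(1)).
\end{equation}
The existence of $f=\lim|\L|^{-1}\ln\ZZ_\L$ is classical. Indeed, by Jensen's inequality and \eqref{dom} below, cutting a torus or a rectangle into pieces changes $\ln\ZZ$ only by a boundary term.

Let $Q_\ell$ be a square of $\ell^2$ sites. We define
\begin{equation}\label{alpha}
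\a^2(\b,z)=\lim_{\ell\to\infty}\ell^{-2}\,\mu_{Q_\ell}\Big[\Big(\sum_{e\ \rm horizontal}\nabla_e\f\Big)^2\Big].
\end{equation}

\begin{lemma}\label{elem}
The limit exists and $\a^2\le\b$, with equality at $z=0$. It is upper semicontinuous, non-increasing in $z$, non-decreasing in $\b$, and strictly increasing in $\b$ where it is positive. There is $\b_1$ such that $\a^2\ge\b/2$ for all $\b\ge\b_1$ and all $z$.
\end{lemma}

\begin{lemma}\label{gap}
If $z>0$ and $\a^2<8\pi$, then $\a=0$.
\end{lemma}

The proofs are in Sec.~\ref{s.sub} and Sec.~\ref{s.gap}. The two main steps are the following.

\begin{theorem}\label{stab}
The function $\a^2$ is continuous at every point where $\a^2>8\pi$.
\end{theorem}

\begin{theorem}\label{doub}
Let $\mathcal A(\tau)=1$ if $\a=0$, and $\mathcal A(\tau)=\sqrt{2\pi}/(\a\vartheta(\tau))$ if $\a>0$. The partition functions of the tori satisfy
\[
\ZZ_{2N,M}/\ZZ_{N,M}^2\longrightarrow\mathcal A(\tau/2)/\mathcal A(\tau)^2 .
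\]
\end{theorem}

Theorem \ref{stab} is proved in Sec.~\ref{s.stab}, and Theorem \ref{doub} in Sec.~\ref{s.dip} and Sec.~\ref{s.pl}. For $\a>0$, both need more than the convergence of $\f$ to a free field. We must also show that no microscopic observable carries information over large distances, except through that field. To this end we prove that a large macroscopic mass disconnects the sign clusters of $\f$. It follows that, if $\a^2>8\pi$, the correlation of $\Delta\f$ decays faster than $|x|^{-4}$ for as long as the field is nearly Gaussian. That decay, in turn, keeps the field nearly Gaussian.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Sigma(z)=\min\{\b:\a^2\ge8\pi\}$. By Lemma \ref{elem} it is well defined, bounded, non-decreasing and lower semicontinuous, with $\Sigma(0)=8\pi$, and $\a^2>8\pi$ for $\b>\Sigma(z)$. By Theorem \ref{stab} the set $\{\a^2>8\pi\}$ is open. This gives \eqref{jump} and the continuity of $\Sigma$. Continuity of $\a^2$ on $\{\b\ge\Sigma(z)\}$ at points of the line follows from upper semicontinuity. By Lemma \ref{gap}, $\a=0$ for $z>0$ and $\b<\Sigma(z)$.

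Put $h(N,M)=\ln\ZZ_{N,M}-\ln\mathcal A(M/N)$. Theorem \ref{doub}, used in both directions, gives $h(2N,2M)-4h(N,M)\to0$, uniformly for $M/N$ in compact sets. Therefore
\[
fNM-h(N,M)=\sum_{k\ge0}4^{-k-1}\big[h(2^{k+1}N,2^{k+1}M)-4h(2^kN,2^kM)\big]\to0 .
\]
Dividing by \eqref{gauss} we obtain \eqref{asym}.

It remains to compare with \cite{F1}. There $\b=8\pi/(1-s)$ for a suitable $s=s(z)$, $N=M=L^R$, and
\[
Z_\L=(1-s)^{-1/2}e^{E_{R+1}|\L|}.
\]
The first factor comes from the zero mode in the normalization $\mathcal N_\L$ of \cite[Sec.~A.1]{F1}; it is omitted there because it does not affect the pressure. Lemma 3.2 and Theorem 3.6 of \cite{F1} give $E_{j+1}-E_j=o(L^{-2j})$ for $j\le R$, with increments independent of $\L$ for $j<R$. Hence $|\L|(E_{R+1}-\b p)\to0$, and the limit \eqref{asym} is $\sqrt{\b/8\pi}$. By the Remark, $\b=\Sigma(z)$.
\end{proof}

Below, $c$ and $C$ are positive constants that may change from line to line. We write $B_r(x)=\{y:|y-x|_\infty\le r\}$, $\partial B_r(x)$ for its outer layer, and $\f(f)=\sum_xf_x\f_x$. Integer parts are understood.

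\section{Correlation Inequalities}
\subsection{Constraints}
A \emph{constraint} is a finite product of factors $e^{-\f(f)^2}$ and $e^{a\cos\f(f)}$ with $a\ge0$, or a limit of positive multiples of such products. Examples are the pins
\[
\d_A=\prod_{x\in A}\d(\f_x),\qquad \Pi_A=\sum_{k\in\Z}\prod_{x\in A}\d(\f_x-2\pi k).
\]
A probability measure is \emph{admissible} if it is a centered Gaussian measure times a constraint. We include limits of zero mass or infinite volume; on unpinned components only observables invariant under the shift by $2\pi$ are then allowed. Adding edges, raising $z$ and lowering $\b$ all add constraints.

The next lemma collects inequalities of Ginibre type \cite{Gi,FP,MMP} and the sine-Gordon form of those of Regev and Stephens-Davidowitz \cite{RS}.

\begin{lemma}\label{gin}
Let $\nu$ be admissible and $\chi(f)=\nu(\cos\f(f))$.
\begin{itemize}
\item[a)] Adding a constraint increases $\chi(f)$ and the mean $\nu(F)$ of any constraint $F$. It decreases $\nu(e^{\f(f)})$, $\nu(\f(f)^2)$ and, for fixed $\psi$, the ratio $\nu(F(\f-\psi))/\nu(F)$.
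\item[b)] $\chi\ge0$ and $\chi(f+g)\chi(f-g)\ge\chi(f)^2\chi(g)^2$. In particular $\chi(f)\ge e^{-\Var\f(f)/2}$.
\item[c)] Shifting the arguments of some factors by constants, and multiplying by $e^{\f(h)}$, does not decrease $\Var\f(f)$. In particular $\nu(e^{\f(f)})\ge e^{\Var\f(f)/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\nu^*$ be $\nu$ modified as in c). Take independent $\f\sim\nu^*$ and $\f'\sim\nu$, and set $\f^\pm=(\f\pm\f')/2$. We have $e^s=e^{s^+}e^{s^-}$ and
\begin{gather*}
(s-a)^2+s'^2=2(s^+-\tfrac a2)^2+2(s^--\tfrac a2)^2,\\
\cos(s-a)+\cos s'=2\cos(s^+-\tfrac a2)\cos(s^--\tfrac a2).
\end{gather*}
So $\mathcal B(P,P')=\E[P(\f^+)P'(\f^-)]$ is a symmetric positive semidefinite form, with $\mathcal B(1,1)=1$.

If $O$ is one of $\f(f)^2$, $\cosh\f(f)$, $-\cos\f(f)$, then $O(\f)-O(\f')=P(\f^+)P(\f^-)$ with $P$ real. Hence $\nu^*(O)\ge\nu(O)$ and, taking $\nu^*=\nu$, any two such observables are positively correlated. Differentiating in the strengths of the factors gives a).

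For $P=\f(f)$, the two variances differ by $4[\mathcal B(P,P)-\mathcal B(P,1)^2]\ge0$. This is c).

For $\nu^*=\nu$ we have $\mathcal B(\cos\f(2f),\cos\f(2g))=\chi(f+g)\chi(f-g)$, and $\chi\ge0$ by expanding the cosine factors. The Cauchy--Schwarz inequality gives the product inequality in b). Iterating $\chi(2f)\ge\chi(f)^4$ gives the last bound there.
\end{proof}

By a), the free measures converge to a translation invariant state $\mu$ on $\Z^2$. We say that $\nu$ \emph{agrees with the gas} on a square $B$ if it is obtained from $\mu_B$, and independent admissible variables outside $B$, by constraints that do not involve the interior of $B$. The most constrained such measure is the Dirichlet one, with $\f=0$ on $\partial B$.

Removing all constraints gives \emph{Gaussian domination}. For a vector field $g$ on the edges of the graph,
\begin{equation}\label{dom}
\nu\big(e^{(g,\nabla\f)}\big)\le e^{\b\|g\|^2/2}.
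\end{equation}
Call a probability measure $Y$ on a square of side $r$ \emph{spread} if squares of side $s\ge1$ have mass at most $Cs/r$. Every path of diameter $cr$ carries one. Superposing radial flows of size $C/(1+|x-y|)$ from the points $y$ shows two facts:
\begin{itemize}
\item $Y$ minus the uniform measure is $\dv g$ with $\|g\|^2\le C$;
\item $Y$ minus its mollification at range $\e r$ is $\dv g$ with $\|g\|^2\le C\e$.
\end{itemize}
By \eqref{dom}, limits for smooth test functions therefore extend, uniformly, to spread measures.

We record two more consequences. Suppose $\nu$ is pinned somewhere, and some average of $\f$ on $A$ has variance at most $V$. After we add $\Pi_A$, the common value on $A$ still has variance at most $V$. Its most likely value is $0$, because $\chi\ge0$. Thus
\begin{equation}\label{mode}
\nu(\d_A)\ge c(1+V)^{-1/2}\,\nu(\Pi_A).
\end{equation}
Next, suppose $e^{\lambda^2V_-/2}\le\nu(e^{\lambda X})\le e^{\lambda^2V_+/2}$ for all $\lambda$. The Paley--Zygmund inequality for $e^{\lambda X}$, with $\lambda=4t/V_-+2/\sqrt{V_-}$, gives
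\begin{equation}\label{pz}
\nu(X\ge t)\ge\tfrac14\exp\{-CV_+/V_--Ct^2V_+/V_-^2\},\qquad t\ge0 .
\end{equation}

\subsection{Clusters}
As in \cite{Lu}, we extend $\f$ along the edges by independent Brownian bridges of diffusion constant $\b$. A \emph{cluster} is a connected component of $\{\f\neq0\}$. A \emph{level} is an element of $2\pi\Z$. There is a \emph{cut} between two sets at a given level if every continuous path joining them meets that level. The level is $0$ unless stated otherwise.

The measure is a Gaussian measure times single-site weights, so it has the following standard properties.
\begin{itemize}
\item The strong Markov property holds. In particular, outside explored clusters the field has the Dirichlet law.
\item The law in a domain is stochastically increasing in the boundary values (FKG).
\item Given $|\f|$, the signs of the clusters are independent and uniform.
\end{itemize}
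If $\nu$ is defined modulo $2\pi$, we denote by $\tilde\nu$ its $\sigma$-finite lift to real fields. Then $\tilde\nu(\d_A)=\nu(\Pi_A)$. The $\tilde\nu$-measure of an event at level $0$ is the mean number of levels at which it occurs.

Given the values at the sites, the edge $xy$ lies in a cluster with probability $(1-e^{-2J_{xy}\f_x\f_y})_+$, where $J_{xy}=1/\b$. Under a tilt $e^{\f(h)}$ with $h\ge0$, we also join $x$ to a \emph{ghost} with probability $(1-e^{-2h_x\f_x})_+$. The following is the absolute-value FKG property of \cite{LO}.

\begin{lemma}\label{fk}
Consider a probability measure with ferromagnetic couplings $J$, even single-site weights and a tilt $h\ge0$. The mean of an increasing function of $|\f|$ and of the connections is increasing in $J$ and $h$. It decreases if a single-site weight is multiplied by a decreasing function of $|\f_x|$. In particular it decreases if $\f$ is pinned to zero at sites or at points of edges.
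\end{lemma}

\begin{proof}
Given $|\f|$, the connections form the FK-Ising model with couplings $J_{xy}|\f_x||\f_y|$ and $h_x|\f_x|$, which is increasing in them. The density of $|\f|$ is a product of single-site weights times the Ising partition function. By Griffiths' inequalities, the logarithm of the latter has non-negative mixed derivatives in $(|\f|,J,h)$. Holley's inequality concludes.
\end{proof}

\section{Effective Temperature}
\subsection{Proof of Lemma \ref{elem}}\label{s.sub}
For $\L\subset\Z^2$ and a vector field $g$, let $(g,\nabla\f)_\L$ be the sum over the edges $(x,x+e_j)$ with $x\in\L$. On edges leaving $\L$, replace $\nabla\f$ by independent Gaussians of variance $\b$. Let $V_\L(g)=\mu_\L|(g,\nabla\f)_\L|^2$. Joining two sets only imposes constraints, so $V_\L(g)$ and $\ln\mu_\L(e^{(g,\nabla\f)_\L})$ are subadditive in $\L$.

Therefore $\a^2=\inf_\ell\ell^{-2}V_{Q_\ell}(e_1)$ exists and is upper semicontinuous. Monotonicity and $\a^2\le\b$ follow from Lemma \ref{gin}a, and the case $z=0$ is explicit.

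Let $X=\ell^{-1}\sum\nabla_e\f$, with the sum as in \eqref{alpha}, so that $X^2\le\sum_e(\nabla_e\f)^2$. Under the weight $e^{-sX^2/2}$ the variance $v$ of $X$ satisfies $dv/ds\le-v^2$, since the fourth moment is at least $3v^2$ by Lemma \ref{gin}c. Hence
\[
\a^{-2}(\b')\ge\a^{-2}(\b)+1/\b'-1/\b\qquad\text{for }\b'<\b .
\]

Finally, at $z=\infty$ and for large $\b$, the variance of any neutral linear observable in a free square is at least half of its Gaussian value (\cite{FS}; see \cite[Theorem 1.1]{KP}). By monotonicity in $z$, $\a^2\ge\b/2$. \qed

\subsection{Variance at Large Scales}
\begin{lemma}\label{upper}
Let $(\b,z)\to(\b_0,z_0)$, $\a=\a(\b_0,z_0)$ and $r\to\infty$. Let $v$ be a continuous vector field on a closed rectangle or on a torus, and $g=r^{-1}v(\cdot/r)$. In any measure obtained by adding constraints to the free gas on the support of $g$,
\[
\limsup\ \ln\nu\big(e^{(g,\nabla\f)}\big)\le\a^2\|v\|_2^2/2 .
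\]
\end{lemma}

\begin{proof}
Use subadditivity over squares of side $\ell$. By Taylor's formula and the symmetries of the square, each contributes $r^{-2}[V_{Q_\ell}(e_1)|v|^2/2+o(1)]$. Incomplete squares are negligible by \eqref{dom}. Then let $\ell\to\infty$.
\end{proof}

For $u\in C_c^\infty$ write $\f_r[u]=\sum_e\nabla_eu(\cdot/r)\,\nabla_e\f$. Along a sequence of measures, call $u$ \emph{saturated} if $\Var\f_r[u]\to\a^2\|\nabla u\|^2$. By Lemmas \ref{upper} and \ref{gin}c, the defect $\a^2\|\nabla u\|^2-\Var\f_r[u]$ is asymptotically a non-negative quadratic form. So the saturated functions form a linear space, closed in the Dirichlet norm. By the same two lemmas, the corresponding $\f_r[u]$ are asymptotically jointly Gaussian.

Fix a radial $u_0\in C_c^\infty$, supported in the unit disc, with $\|\nabla u_0\|=1$. Set
\[
t(r)=\mu\big(\f_r[u_0]^2\big).
\]

\begin{lemma}\label{lower}
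For fixed $(\b,z)$, $t(r)\to\a^2$ as $r\to\infty$.
\end{lemma}

\begin{proof}
We may assume $\a>0$. We use reflection positivity through spectral representations; see \cite{DKLM} for a related use of them.

If $g$ is a plane wave times a periodic field, subadditivity gives a limit $s(g)=\lim V_\L(g)/|\L|$ along large parallelograms. The function $\sqrt s$ is a seminorm, bounded through \eqref{dom}. It vanishes on curls of bounded functions, which contribute only boundary terms. So for $p\ne0$ we may define $S(p)=s(g)$, with $g$ any plane wave such that $\dv g=e^{ipx}$. From $s\le\ell^{-2}V_{Q_\ell}$ we get
\begin{equation}\label{Sup}
\limsup_{p\to0}|p|^2S(p)\le\a^2 .
\end{equation}
We can compute $s$ on infinite strips, sending the width to infinity afterwards. On a strip, the layers, taken modulo $2\pi$, form a reversible Markov chain. Its transfer operator $P$ is compact and has a positive kernel, so correlations decay exponentially.

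Take a horizontal strip, where $P\ge0$ as an operator. Let $Y_n$ be the sum of the gradients between the columns $n$ and $n+1$, and let $\Psi$ be the mean of $Y_0$ given column $0$. By reflection, $\E[Y_{-1}Y_n]=-(\Psi,P^n\Psi)\le0$ for $n\ge0$. The spectral density of $(Y_n)$ is therefore smallest at zero, and
\begin{equation}\label{Saxis}
(2-2\cos k)\,S(k,0)\ge\a^2 .
\end{equation}

Now take the diagonal strip $0\le x_1-x_2<2H$, with layers $x_1+x_2=2n$. Reflection in the odd layers gives $P\ge0$ again. Set $k=p_1-p_2\ne0$ and $w=2-2\cos(p_1+p_2)$. Consider
\[
\sum_{x_1+x_2\ \rm even}e^{ipx}(\f_{x+e_1-e_2}-\f_x).
\]
It is the Fourier transform in $n$ of a function of the $n$-th layer that depends on $p$ only through $k$. Its variance per layer is thus of the form
\[
\int_{[0,1)}\frac{1-\lambda^2}{(1-\lambda)^2+\lambda w}\,d\varrho_k(\lambda),\qquad\varrho_k\ge0 ,
\]
and the reciprocal of this is concave in $w$. Let $(2-2\cos k)\tilde S(p)/4$ be the limiting variance per site. The indicator of the even sites is $(1+e^{i\pi(x_1+x_2)})/2$, so $\tilde S^{1/2}=S^{1/2}+O(1)$ near $p=0$.

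At fixed $k$, the function $\Gamma(w)=\a^2/\tilde S$ is concave. By \eqref{Sup}, $\Gamma(0)\ge(1-o(1))k^2/2$. By \eqref{Saxis}, $\Gamma(w_0)\le(1+o(1))k^2$ at $w_0=2-2\cos k$. So for $w\ge w_0$,
\[
\Gamma(w)\le(1+o(1))(w+k^2)/2=(1+o(1))|p|^2 .
\]
With the symmetry $p_2\to-p_2$, this proves $|p|^2S(p)\to\a^2$ as $p\to0$ off the diagonals.

Finally let $f=\dv g$, with $g$ finitely supported. Sum $V_{Q_\ell}$ over all translates of $g$, divide by $\ell^2$, and use Parseval's identity. As $\ell\to\infty$ we obtain $\mu(\f(f)^2)\ge\int|\hat f|^2S\,d^2p/(2\pi)^2$. Hence $\liminf t(r)\ge\a^2$, and Lemma \ref{upper} gives the opposite bound.
\end{proof}

\subsection{Gaussian Limit}
From here to the end of Sec.~\ref{s.con} we consider a sequence $(\b,z)\to(\b_0,z_0)$ with $\a=\a(\b_0,z_0)>0$, together with lengths $\xi\to\infty$, such that
\begin{equation}\label{W}
t(r)\to\a^2\quad\text{whenever }r\to\infty\text{ and }r<\xi .
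\end{equation}
Statements refer to all late enough terms of the sequence, with uniform constants. By Lemma \ref{lower}, a constant sequence with $\xi=\infty$ is allowed.

Let $\Phi$ be the free field of covariance $\a^2(-\Delta)^{-1}$, with an independent additive constant uniform modulo $2\pi$.

\begin{lemma}\label{gff}
Under $\mu$, the field rescaled by $r$ converges in law to $\Phi$, if $r\to\infty$ and $r<\xi$.
\end{lemma}

\begin{proof}
The translates of $u_0$ are saturated. Their span is dense in the Dirichlet norm, because $\hat u_0\ne0$ almost everywhere. This gives the limit for neutral test functions.

Let $f$ have non-zero integer charge, and let $f'$ be its translate by a distance $Dr$. By Lemma \ref{gin}b, $\chi(f)^4\le\chi(f-f')$. The limit of the right side tends to zero as $D\to\infty$. So $\chi(f)\to0$.
\end{proof}

\section{Estimates}
\subsection{Paths}
For a given center, let $X_r$ be the average of $\f$ on $\partial B_r$. Let $D_r$ be the supremum of the $T$ for which some continuous path from $\partial B_r$ to $\partial B_{2r}$ has $|\f-X_r|>T$ throughout.

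\begin{lemma}\label{path}
There are constants $\rho,s_0,c,C$ such that, in any free square $\L$ containing the squares involved,
\[
\mu_\L(D_r>T)\le Ce^{-cT^2},\qquad
q:=\tilde\mu_\L(\text{cut between }B_{2s}\text{ and }\partial B_{\rho s})\ge c,
\]
for all $T\ge0$, $r<\xi$ and $s_0\le s<\xi/\rho$.
\end{lemma}

\begin{proof}
\emph{Step 1: deep paths are controlled by the number of clusters.}
Let $n$ be the number of clusters meeting $B_r$ and $\partial B_{2r}$. Given such a cluster $\mathcal C$, write $X_r=\pm m_{\mathcal C}+X'$, where $m_{\mathcal C}\ge0$ is the contribution of $\mathcal C$. The remaining field is pinned on a crossing path. By \eqref{dom}, $|X'|>t$ has conditional probability at most $2e^{-c_0t^2}$.

If $\f<X_r-T$ on a crossing path, shift $\f$ so that $X_r\in[T-2\pi,T)$. The path then lies in a negative cluster. For $T\ge2\pi$ it follows that
\begin{equation}\label{st1}
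\mu_\L(D_r>T)\le4\,\tilde\mu_\L\Big[\sum_{\mathcal C}e^{-c_0(T-2\pi+m_{\mathcal C})^2}\Big]
\le Ce^{-c_1T^2}\,\tilde\mu_\L\big[n\,e^{-c_1X_r^2}\big],
\end{equation}
with $c_1=c_0/2$. In the last step we used that the mean of $e^{-c_1X_r^2}$ given $\mathcal C$ is at least $ce^{-c_0m_{\mathcal C}^2}$.

We prove $\mu_\L(D_r>T)\le Ae^{-c_1T^2}$, for all centers, by induction on $r$. We shall choose $\rho$, then $s_0$, then $A$. Since $\tilde\mu_\L[e^{-c_1X_r^2}]\le C$ and $n\le Cr$, \eqref{st1} covers $r\le4\rho s_0$. For larger $r$ put $s=r/4\rho$.

\emph{Step 2: cuts.}
Let $X=X_{2s}-X_{\rho s/2}$. By Lemmas \ref{gff} and \ref{gin}a, its variance is at least $c\ln\rho$ for $s\ge s_0(\rho)$. So \eqref{pz} holds with $V_\pm$ of order $\ln\rho$. If $X\ge2T+2\pi$ and $D_{2s},D_{\rho s/2}\le T$, there is a cut at some level. Taking $c_1T^2=2\ln A$,
\begin{equation}\label{st2}
q\ge ce^{-CT^2/\ln\rho}-2/A\ge cA^{-1/4},
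\end{equation}
provided $\rho$, and then $A$, are large.

\emph{Step 3: cuts in the presence of a pin.}
Let $\gamma\subset B_{2s}$ contain a path from $\partial B_s$ to $\partial B_{2s}$. Let $\mu^0$ be the Dirichlet measure on $B_{\rho s}$. Explore the clusters of $\partial B_{\rho s}$. By Lemma \ref{gin}a and \eqref{mode},
\begin{equation}\label{st3}
\mu_\L(\Pi_\gamma)\ge\tilde\mu_\L(\d_\gamma;\text{cut})\ge q\,\mu^0(\d_\gamma)\ge c_\rho q\,\mu^0(\Pi_\gamma)\ge c_\rho q\,\mu_\L(\Pi_\gamma).
\end{equation}
So, with $\gamma$ pinned to zero, the cut has probability at least $c_\rho q$.

\emph{Step 4: counting.}
Cover $\partial B_{3r/2}$ by $C\rho$ squares $B_s(x_i)$. Let $n_i$ count the clusters joining $B_s(x_i)$ to $\partial B_{\rho s}(x_i)$, so that $n\le\sum_in_i$. Explore the clusters of $B_s(x_i)$ one at a time. By Lemma \ref{fk} and Step 3,
\[
\tilde\mu_\L(n_i\ge j+1)\le(1-c_\rho q)\,\tilde\mu_\L(n_i\ge j),\qquad j\ge2 .
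\]
Given $n_i\ge2$, crossings of both signs occur with probability at least $1/2$. This can happen only at levels within $D_s$ of $X_s$. So $\tilde\mu_\L(n_i\ge2)\le C(1+\mu_\L(D_s))\le C\sqrt{\ln A}$. Therefore
\[
\tilde\mu_\L\big[n\,e^{-c_1X_r^2}\big]\le C\rho+\sum_i\tilde\mu_\L[(n_i-1)_+]\le C_\rho A^{1/2}.
\]
For large $A$, \eqref{st1} closes the induction. The bound on $q$ is \eqref{st2}.
\end{proof}

\begin{lemma}\label{comp}
Let $\nu$ agree with the gas on $B_R$, with $\rho s_0\le R<\xi$. Let $\nu'$ be obtained from $\nu$ by constraints that do not involve the interior of $B_R$. Then the densities of the field on $B_{R/\rho}$, modulo $2\pi$, satisfy $\nu'\le C\nu$.
\end{lemma}

\begin{proof}
Take $\gamma=B_{2R/\rho}$. By \eqref{st3}, $\nu'(\Pi_\gamma)\le\mu^0(\Pi_\gamma)\le C\mu_{B_R}(\Pi_\gamma)\le C\nu(\Pi_\gamma)$. By Lemma \ref{gin}a, the ratio of the two densities on $\gamma$ is largest at zero.
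\end{proof}

In particular $\nu\le C\mu_{B_R}$ on $B_{R/\rho}$. So the bound on $D_r$ holds for $\nu$ too, when $2r\le R/\rho$.

\subsection{Decoupling}
Let $\mathcal F_r$ be generated by the field on $B_r$, and $\mathcal F'_R$ by the field outside the interior of $B_R$. Each of the two is taken modulo $2\pi$.

\begin{lemma}\label{hyp}
There are $L,r_0,c,C$ with the following property. Let $r\ge r_0$ and $R=Lr$, and let $\nu$ agree with the gas on $B_{\rho R}$, where $\rho R<\xi$. If $F$ is $\mathcal F_r$-measurable and $G$ is $\mathcal F'_R$-measurable, then
\begin{equation}\label{hc}
\nu|FG|\le C\|F\|_{3/2}\|G\|_{3/2},\qquad |\operatorname{Cov}(F,G)|\le(1-c)\|F\|_2\|G\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: a pinned annulus.}
Let $A=B_{2r}$, $A'=\partial B_{R/2}$ and $I=B_{R/2\rho}\setminus B_{2\rho r}$. Let $\f^0$ be the Dirichlet field in any domain that contains $B_{R/2}\setminus B_{2r}$ and is contained in $B_R\setminus B_r$. By the Markov property and Lemma \ref{comp},
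\[
\mu(\Pi_I\Pi_{A\cup A'})\le\mu(\Pi_I\Pi_A\Pi_{A'})\le C\mu(\Pi_I)\mu(\Pi_A)\mu(\Pi_{A'}).
\]
By \eqref{mode}, $\mu(\Pi_{A\cup A'})\ge c(\ln L)^{-1/2}\mu(\Pi_A)\mu(\Pi_{A'})$. So, by Lemma \ref{gin}a, the law of $\f^0$ on $I$ is at most $C\sqrt{\ln L}\,\mu$.

Choose four annuli $B_{2s}\setminus B_{s-1}$ in $I$, with consecutive radii in ratio of order $L^{1/3}$. By Lemma \ref{gff}, the three increments of $X_s$ are all at most $w$ in modulus with $\mu$-probability at most $(Cw/\sqrt{\ln L})^3+o(1)$, as $r\to\infty$. Take $w=c(\ln L)^{1/3}$. Then one of the four $X_s$ has variance at least $c(\ln L)^{2/3}$ for $\f^0$.

Apply \eqref{pz} with $V_+=C\ln L$, and Lemma \ref{path}. For any $\theta>0$, if $L$, then $r$ and $a$, are large,
\begin{equation}\label{low}
\mathbb P\big(X_s(\f^0)\le-4a,\ D_s(\f^0)\le a\big)\ge e^{-\theta a^2}.
\end{equation}

\emph{Step 2: forcing a cut.}
Let $a$ be a large level, and let $l,l'$ be the levels nearest to $X_r$, $X_R$. Reveal the field in $B_r$ and outside $B_R$. Then reveal the components of $\{|\f-l|>a\}$ attached to $\partial B_r$, and those of $\{|\f-l'|>a\}$ attached to $\partial B_R$. Call the outcome \emph{good} if they do not reach $\partial B_{2r}$ and $\partial B_{R/2}$, respectively. It is bad with probability at most $Ce^{-c_2a^2}$, with $c_2$ independent of $L$.

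Let $\mathcal E_\pm$ be the event of a cut at level $l'\pm2a$ between $B_{\rho r}$ and $\partial B_R$. Suppose the outcome is good and $l\le l'$. The unrevealed field is stochastically smaller than $l'+a+\f^0$, so by \eqref{low} $\mathcal E_-$ has conditional probability at least $e^{-\theta a^2}$. If $l>l'$, the same holds for $\mathcal E_+$.

On the other hand, $\mathcal E_\pm$ is decided by an exploration from $\partial B_R$ alone. When it occurs, the law $\nu'$ inside is, modulo $2\pi$, a Dirichlet law in a domain containing $B_{\rho r}$. With $\nu^0$ the Dirichlet law on $B_{\rho r}$, Lemma \ref{comp} gives
\begin{equation}\label{two}
c\nu^0\le\nu'\le C\nu\qquad\text{on }\mathcal F_r .
\end{equation}

\emph{Step 3: conclusion.}
For $E\in\mathcal F_r$ and $E'\in\mathcal F'_R$, Step 2 gives
\[
\nu(E\cap E')\le Ce^{\theta a^2}\nu(E)\nu(E')+Ce^{-c_2a^2}.
\]
With $\theta=c_2/4$ and the best $a$, this is at most $C[\nu(E)\nu(E')]^{3/4}$. Integrating over the level sets of $|F|$ and $|G|$ proves the first bound.

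For the second, let $F,G$ be centered with norm one, and let $b=\nu^0(F)$. By \eqref{two}, $\nu'[(F-b)^2]\le C\nu'[(F-g)^2]$ for every constant $g$. So Step 2 gives
\[
\nu[(F-b)^2;\text{good}]\le Ce^{\theta a^2}\nu[(F-G)^2].
\]
If $\nu(FG)\to1$ along a sequence, then $F-b\to0$ in probability. As $F$ is centered and bounded in $L^2$, it follows that $\|F\|_{3/2}\to0$. This contradicts the first bound.
\end{proof}

By the Markov property, the second bound can be iterated over scales. We do so in $\mu_{B_R}$ and use Lemma \ref{comp}. We obtain $c>0$ such that, if $\nu$ agrees with the gas on $B_R$, $R<\xi$, $r\le R/C$ and $F$ is $\mathcal F_r$-measurable,
\begin{equation}\label{mix}
|\nu(F)-\mu(F)|\le C(r/R)^c\,\mu_{B_R}(F^2)^{1/2}.
\end{equation}

\section{Screening by a Mass}
Let $N\to\infty$ with $N=o(\xi)$, and measure lengths in units of $N$. We consider two geometries.
\begin{itemize}
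\item \emph{Plane.} Here $\nu=\mu$, and $N$ is a power of two. The region $U$ is a square annulus made of dyadic squares. The sets $U_1,U_2$ are disjoint concentric square annuli in its interior.
\item \emph{Torus.} Here the parameters are fixed, $\nu$ is the gas on the $N\times M$ or the $2N\times M$ torus, and $U$ is the whole torus. We take $U_1=\{\frac1{32}\le|x_1|\le\frac1{16}\}$ and $U_2=\{\frac18\le|x_1|\le\frac3{16}\}$.
\end{itemize}
Let $Q=N^{-2}\sum_{x\in NU}\f_x^2$, and let $\nu_m$ be the probability measure proportional to $e^{-m^2Q/2}\tilde\nu$. A single-site mass preserves the sign symmetry of the clusters. Its drawback is that $Q$ is of order $\ln N$, and we deal with this first.

\subsection{Renormalization of the Mass}
For a square of side $2^{j+1}$, let $q_j$ be the empirical variance of the averages of $\f$ on its four quarters. On a square of side $2^J$, the mean of $\f^2$ is the squared mean of $\f$ plus the sum over $j<J$ of the means of the $q_j$. Take $2^J\in(\e N/2,\e N]$. Average this identity over the dyadic squares of $U$ in the plane, and over all translates on the torus. We get
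\[
Q=Q_\e+T,\qquad T=\sum_{j<J}T_j .
\]
Here $Q_\e$ depends only on averages at scale $\e N$, and $T_j$ is $|U|$ times an average of translates of $q_j$. Put $\bar T_j=|U|\mu(q_j)$ and $\bar T=\sum_{j<J}\bar T_j$.

\begin{lemma}\label{wick}
For all $\lambda>0$ and $k<\infty$, $\ \lim_{\e\to0}\limsup_N\|e^{-\lambda(T-\bar T)}-1\|_{L^k(\nu)}=0$.
\end{lemma}

\begin{proof}
Let $d=2^j/N$. Pin a grid of spacing of order $Nd^{1/2}$; this increases the mean of the constraint $e^{-\lambda T_j}$. Keep only the terms of $T_j$ at distance at least $Nd^{3/4}$ from the grid. They form $O(1/d)$ independent non-negative variables, one for each cell, with second moments $O(d^2)$. By \eqref{mix}, their total mean is at least $\bar T_j-Cd^c$. Since $e^{-x}\le1-x+x^2/2$ for $x\ge0$,
\[
\nu\big(e^{-\lambda(T_j-\bar T_j)}\big)\le\exp\{C\lambda d^c+C\lambda^2d\}.
\]
H\"older's inequality with exponents $d^{-1/2}$ gives $\nu(e^{-\lambda(T-\bar T)})\le1+o_\e(1)$. By \eqref{mix} and Jensen's inequality, this mean is also at least $1-o_\e(1)$. As $\lambda$ is arbitrary, the claim follows.
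\end{proof}

Suppose that $\f$ converges to $\Phi$ under $\nu$. This is Lemma \ref{gff} in the plane; on the torus it is proved in Sec.~\ref{s.dip}, using only results for the plane. For the Gaussian field, the normalized weights $e^{-m^2Q_\e/2}$ converge in every $L^k$, as $\e\to0$, to the normalized exponential of $-\frac{m^2}2\int_U:\!\Phi^2\!:$. So Lemma \ref{wick} has the following consequences.
\begin{itemize}
\item[i)] The density of $\nu_m$ with respect to $\nu$, modulo $2\pi$, is bounded in $L^2$. In any joint limit of $\f$ with other variables, passing from $\nu$ to $\nu_m$ is a reweighting by a function of $\Phi$ only.
\item[ii)] Under $\nu_m$, $\f$ converges to the Gaussian field of covariance $\GG=(-\Delta/\a^2+m^21_U)^{-1}$. Laplace transforms converge too, by Gaussian domination.
\item[iii)] The ratio $\tilde\nu_{N,M}(e^{-m^2Q/2})^2/\tilde\nu_{2N,M}(e^{-m^2Q/2})$ for the two tori is asymptotic to its value at $z=0$, $\b=\a^2$. Indeed $\bar T$ cancels in it exactly.
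\end{itemize}

\subsection{Disconnection of the Clusters}
\begin{lemma}\label{screen}
Suppose that $\f$ converges to $\Phi$ under $\nu$. Let $E$ be the event that some cluster crosses both $U_1$ and $U_2$. Then $\lim_{m\to\infty}\limsup_N\nu_m(E)=0$.
\end{lemma}

\begin{proof}
In the plane we argue in a free square so large that it can replace $\mu$; this is allowed because $E$ is a local event. Let $n$ count the clusters crossing both sets, and let $y=1+\nu_m(n)$. Exploring clusters one at a time, Lemma \ref{fk} gives $\nu_m(n\ge j)\le\nu_m(E)^j$. Hence
\begin{equation}\label{bk}
\nu_m(E^c)\le1/y .
\end{equation}

At fixed $m$, $y$ is bounded in $N$. To see this, consider the event $X_{\e N}<-T$, $X_{\e^2N}>T$ around a given center. By ii), its limiting probability tends to $1/8$ as $\e\to0$. By i) and Lemma \ref{path}, $D_{\e N},D_{\e^2N}\le T$ with probability close to one, if $T$ is large. So a cut between $B_{\e^2N}$ and $\partial B_{2\e N}$ has probability at least $1/10$. As in \eqref{bk}, the mean number of clusters joining these two sets is bounded, and finitely many such squares cover $U_1$. We pass to a subsequence along which $y$ converges, and omit terms $o(1)$ below.

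Let $f_i=N^{-2}1_{NU_i}$ and $Z_i=\nu_m(e^{t\f(f_i)})$. Elementary bounds on the massive Green function give, for $m\ge1$,
\[
\theta:=(f_1,\GG f_2)\le Ce^{-cm},\qquad \GG f_i\ge c/m^2\ \text{ on }U_i .
\]
A path crossing $U_i$ carries a spread measure $Y$, with $(Y,\GG Y)\le C$. If the path is pinned, we may replace $f_i$ by $f_i-sY$ and then remove the pin by Lemma \ref{gin}a. Optimizing over $s$, we find that pinning any set that contains such a path gives
\begin{equation}\label{cap}
\nu_m^{\rm pinned}\big(e^{t\f(f_i)}\big)\le e^{-\kappa t^2}Z_i,\qquad\kappa=c/m^4 .
\end{equation}

Let $P_1$ be $\nu_m$ tilted by $tf_1$, with ghost $\mathfrak g_1$. Let $P_{12}$ be $\nu_m$ tilted by $t(f_1+f_2)$, with ghosts $\mathfrak g_1,\mathfrak g_2$ and normalization $Z_{12}\ge Z_1Z_2$. A cluster not joined to $\mathfrak g_i$ receives from that tilt the weight $e^{-t\sum f_i|\f|}\le1$. Let $E'$ be the event that a cluster joined to $\mathfrak g_1$ crosses $U_2$. By Lemma \ref{fk},
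\[
\nu_m(E)\le P_1(E),\qquad P_1(E')\le P_{12}(E').
\]

On $E\setminus E'$, one of the $n$ clusters is not joined to $\mathfrak g_1$. Summing over that cluster and using \eqref{cap} outside it,
\[
P_1(E\setminus E')\le(y-1)e^{-\kappa t^2}.
\]
Next condition on the union of the clusters joined to $\mathfrak g_1$. The rest has the Dirichlet law times $e^{-t\sum f_1|\f|}$. By Lemma \ref{fk}, this factor lowers the mean of $e^{t\f(f_2)}$. So \eqref{cap} gives
\[
P_{12}(E',\,\mathfrak g_1\not\leftrightarrow\mathfrak g_2)\le e^{-\kappa t^2}Z_1Z_2/Z_{12}\le e^{-\kappa t^2}.
\]
Finally, summing over the sign of each cluster,
\[
P_{12}(\mathfrak g_1\not\leftrightarrow\mathfrak g_2)=\nu_m\big(e^{t\f(f_1-f_2)}\big)/Z_{12}=e^{-2\theta t^2}.
\]
Together with \eqref{bk}, these bounds give
\[
1/y\ge e^{-2\theta t^2}-y\,e^{-\kappa t^2}.
\]
Choose $\kappa t^2=2\ln y+b$ with $b>0$, and put $\omega=2\theta/\kappa$. Then $y^{1-2\omega}\le e^{\omega b}(1+e^{-b})$. Let $m\to\infty$, so that $\omega\to0$, and then $b\to\infty$. We get $y\to1$, and $\nu_m(E)\le y-1$.
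\end{proof}

In the plane, let $A$ be the hole of $U$ and $A'$ its exterior, and put $\d=\nu_m(E)$. Explore the clusters of $A'$. On $E^c$, the conditional law $\nu'$ on $A$ is a massive Dirichlet law. By Lemma \ref{gin}a it satisfies $\nu'\le\lambda\nu_m$, where $\lambda=\nu'(\d_A)/\nu_m(\d_A)\ge1$. Since $\nu_m(\lambda;E^c)\le1$, we conclude:
\begin{itemize}
\item[iv)] Under $\nu_m$, the fields on $A$ and $A'$ are independent up to $2\d$ in total variation.
\item[v)] Pinning $A'$ changes the law on $A$ by at most $\d$, since it is a weaker constraint than those defining $\nu'$.
\end{itemize}

\begin{lemma}\label{markov}
Let $r\to\infty$ with $r=o(\xi)$, and let $O$ be an open set of the plane or of the torus. Consider measures that agree with the gas on small squares covering $rO$. Then every $u\in C_c^\infty(O)$ is saturated. Moreover the $\f_r[u]$ are asymptotically independent of the whole field outside $rO$.
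\end{lemma}

\begin{proof}
Passing to a subsequence, we may compare $r$ with a power of two. Let $u$ be supported in the hole of $U$. Then $\GG(-\Delta u)=\a^2u$. By ii) and v), with $A'$ pinned the variance of $\f_r[u]$ is asymptotically at least $\a^2\|\nabla u\|^2-o_m(1)$. Removing the mass increases it. So $u$ is saturated in every measure that agrees with the gas on a square containing $U$. A partition of unity extends this to $C_c^\infty(O)$.

Let $X=\f_r[u]$, and condition on the field outside $rO$; we may assume $O$ bounded. Let $\bar X$ be the conditional mean and $V^0$ the Dirichlet variance. By Lemma \ref{gin}c, $\Var\bar X\le\Var X-V^0\to0$. By the same lemma, the conditional mean of $e^{sX}$ is at least $e^{s\bar X+s^2V^0/2}$. Its average tends to $e^{s^2\a^2\|\nabla u\|^2/2}$. So it converges to that constant in $L^1$.
\end{proof}

\subsection{Proof of Theorem \ref{doub} for $\a>0$}\label{s.dip}
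By Lemma \ref{markov} and a partition of unity, all smooth functions on the torus are saturated. To prove that $\f$ converges to $\Phi$, it remains to show that $\chi(f)\to0$ when $f$ has integer charge $k\ne0$.

Pin $B_{\e N}$, which increases $\chi(f)$. Let $u$ be a smoothing of $\frac k{2\pi}\ln(|x|/2\e)$ that vanishes near the pin and is constant beyond a fixed radius. Then $\f(f)-\f_N[u]$ has variance bounded uniformly in $\e$. By Lemmas \ref{gin}b and \ref{markov},
\[
\limsup\chi(f)^2\le Ce^{-\a^2\|\nabla u\|^2/2},
\]
and the right side vanishes as $\e\to0$. So i)--iii) and Lemma \ref{screen} apply on the torus.

Let $\mathcal L_0$ and $\mathcal L_N$ be the columns $x_1=0$ and $x_1=N$. Write $\ZZ(m)=\ZZ\,\tilde\nu(e^{-m^2Q/2})$. The $2N\times M$ torus with both columns pinned splits into two copies of the $N\times M$ torus with $\mathcal L_0$ pinned. Therefore
\begin{equation}\label{glue}
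\frac{\ZZ_{2N,M}(m)}{\ZZ_{N,M}(m)^2}=
\frac{\nu_m^{N,M}(\d_{\mathcal L_0})^2}{\nu_m^{2N,M}(\d_{\mathcal L_0})\ \nu_m^{2N,M}(\d_{\mathcal L_0}\mid\f=0\text{ on }\mathcal L_N)} .
\end{equation}
Let $\varpi$ be the mean of $\d_{\mathcal L_0}$ when the columns $x_1=\pm N/4$ are pinned. It is the same on both tori. By Lemma \ref{gin}a, the three means in \eqref{glue} are at most $\varpi$. Exploring the clusters of those two columns shows that they are at least $\nu_m(E^c)\varpi$. So \eqref{glue} tends to one as $N\to\infty$ and then $m\to\infty$.

The same holds at $z=0$, $\b=\a^2$. By iii), $\ZZ_{2N,M}/\ZZ_{N,M}^2$ is asymptotic to its value in that Gaussian model, which is given by \eqref{gauss}. \qed

\section{Stability of the Dipole Phase}\label{s.stab}
\subsection{Contraction of Odd Observables}\label{s.con}
Let $\varrho(r,K)$ be the supremum of $\mu(FG)$ over $F\in L^2(\mathcal F_r)$ and $G\in L^2(\mathcal F'_{Kr})$ of norm at most one, with $F$ odd under $\f\to-\f$ and invariant under the rotation by $\pi/2$.

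\begin{lemma}\label{contr}
Assume \eqref{W}. Fix $K\ge\max\{L,32\}$, and let $r=o(\xi)$ tend to infinity along powers of two. Then
\[
\limsup\varrho(r,K)\le(4/K)^{d_*},\qquad d_*=\min\{\a^2/4\pi,\,3\}.
\]
\end{lemma}

\begin{proof}
By \eqref{hc}, truncating $F$ and $G$ at $\pm b$ changes $\mu(FG)$ by $O(b^{-1/3})$. So we may assume them uniformly bounded. Pass to a joint limit $(F,G,\Phi)$ at scale $N=r$. Let $\Phi_-$ and $\Phi_+$ be the restrictions of $\Phi$ to $|x|<2$ and to $|x|>K/2$.

Apply Lemma \ref{markov} to the sets $|x|>2$, $|x|<K/2$ and $2<|x|<K/2$. By the Markov decomposition of $\Phi$,
\[
\E[F|\Phi]=\bar F(\Phi_-),\qquad\E[G|\Phi]=\bar G(\Phi_+),\qquad\E[FG|\Phi]=H(\Phi_-,\Phi_+).
\]
We claim that $H=\bar F\bar G$. Put the mass on the annulus $U$ between the squares of half-sides $4$ and $8$, and let $\E_m$ be the limit of $\nu_m$. By i), the conditional means are unchanged. By iv) and Lemma \ref{screen}, for bounded functions $a_\pm$ of $\Phi_\pm$,
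\[
\E_m[Ha_-a_+]-\E_m[\bar Fa_-]\,\E_m[\bar Ga_+]\to0\qquad(m\to\infty).
\]
The two regions are at positive distance from $U$. So the Gaussian law of $(\Phi_-,\Phi_+)$ under $\E_m$ converges in total variation to the law with $\Phi=0$ on $U$. This is a product law, equivalent to the lift of the original one. The claim follows, and $\mu(FG)\to\E[\bar F\bar G]$.

The traces of $\Phi$ on the circles $|x|=e^s$, modulo $2\pi$, form a stationary reversible Markov process in $s$. The circle average is a Brownian motion on $\R/2\pi\Z$ with variance $\a^2s/2\pi$. The angular mode $n$ is an independent Ornstein--Uhlenbeck process of rate $|n|$. The eigenfunctions are a character $e^{ik\theta}$ of the average times Hermite polynomials in modes $n_1,\dots,n_j$. They decay at rate
\[
k^2\a^2/4\pi+|n_1|+\dots+|n_j| .
\]
If $k\ne0$, the rate is at least $\a^2/4\pi$. If $k=0$, the only odd eigenfunctions of rate less than $3$ are the single modes with $|n|=1,2$. These are orthogonal to functions invariant under the rotation by $\pi/2$. Since $\bar F$ has the symmetries of $F$, we get $\E[\bar F\bar G]\le(4/K)^{d_*}$.
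\end{proof}

\subsection{Proof of Theorem \ref{stab}}
Let $\a^2=\a^2(\b_0,z_0)>8\pi$, so that $d_*>2$. Fix $a\in(0,2)$ with $2+a/2<d_*$. Fix a large power of two $K$ with $(4/K)^{d_*}<K^{-2-a/2}$. (The constant $L$ of Lemma \ref{hyp} can be taken the same for all the sequences below, since a diagonal subsequence of such sequences is again one.)

Let $t^0(r)$ be the variance of $\f_r[u_0]$ in the Dirichlet measure on $B_{2r}$ at $(\b_0,z_0)$. By Lemma \ref{markov}, $t^0(r)\to\a^2$. By Lemma \ref{gin}a and continuity in finite volume,
\begin{equation}\label{lsc}
\liminf_{(\b,z)\to(\b_0,z_0)}t(r)\ge t^0(r)\qquad\text{for each }r .
\end{equation}
For $\d>0$, let $\xi=\xi(\b,z,\d)$ be the first integer $r$ with $t(r)<t^0(r)-\d$, or $\infty$ if there is none. At fixed $\d$, \eqref{lsc} shows that $\xi\to\infty$ as $(\b,z)\to(\b_0,z_0)$.

We claim that, for all small $\d$ and all $(\b,z)$ within $\d$ of $(\b_0,z_0)$,
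\begin{equation}\label{step}
\varrho(r,K)\le K^{-2-a/2}\qquad\text{for the powers of two }r\in[1/\d,\d\xi].
\end{equation}
Indeed, a sequence of counterexamples with $\d\to0$ would satisfy \eqref{W}, by the definition of $\xi$ and Lemma \ref{upper}. It would contradict Lemma \ref{contr}.

Fix such a $\d$. The observable $\Delta\f_0$ is odd and rotation invariant, and so are its conditional means given $\mathcal F'_r$. By the Markov property, \eqref{step} can be iterated:
\[
\|\mu(\Delta\f_0\,|\,\mathcal F'_r)\|_2\le C\min\{r,\xi\}^{-2-a/2}.
\]
Let $\Gamma(x)=\mu(\Delta\f_0\,\Delta\f_x)$. Conditioning outside disjoint squares around $0$ and $x$, we get
\begin{equation}\label{dec}
|\Gamma(x)|\le C\,(1+\min\{|x|,\xi\})^{-4-a}\qquad\text{for all }x .
\end{equation}

Suppose that $\xi<\infty$ along a sequence $(\b,z)\to(\b_0,z_0)$. Let $\omega=u_0*u_0$, so that $\omega(x)=\omega(0)-|x|^2/4+O(|x|^4)$. By Poisson summation,
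\[
t(r)=r^2\sum_x\Gamma(x)\,\omega(x/r)+O(r^{-2}).
\]
Take $R=\xi^{1+a/4}$, and recall that $t(R)\le C$ by \eqref{dom}. For $r\le\xi$, \eqref{dec} gives
\begin{align*}
t(r)&=r^2\sum_x\Gamma(x)\,[\omega(x/r)-\omega(x/R)]+O(r^{-2}+r^2/R^2)\\
&=-\frac14\sum_{|x|\le r}|x|^2\Gamma(x)+O(r^{-a}+\xi^{-a/2}).
\end{align*}
Hence $|t(\xi)-t(r)|\le C(r^{-a}+\xi^{-a/2})$. Using \eqref{lsc} and then letting $r\to\infty$, we find $\liminf t(\xi)\ge\a^2$. This contradicts $t(\xi)<t^0(\xi)-\d$.

So $\xi=\infty$ in a neighborhood of $(\b_0,z_0)$. By Lemma \ref{lower}, $\a^2(\b,z)\ge\a^2-\d$ there. As $\d$ is arbitrary and $\a^2$ is upper semicontinuous, it is continuous at $(\b_0,z_0)$. \qed

\section{Plasma Phase}
In this section $z>0$ and $\b$ are fixed. In a square block, let $a_e$ be the average of $\f$ on the side $e$, and let $b$ be the mean of the four $a_e$. Put $y(\ell)=\mu_{Q_\ell}(\cos b)$, which is positive because $z>0$. For a linear observable $X$ we now write $\chi(X)$ for the mean of $\cos X$.

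We shall \emph{weaken} a rectangle tiled by blocks of side $\ell\ge\kappa\b$. This means that the edges between two facing sides are replaced by the single factor $e^{-\kappa(a_e-a_{e'})^2/2}$. By the Cauchy--Schwarz inequality, this removes a constraint.

\subsection{Proof of Lemma \ref{gap}}\label{s.gap}
\begin{lemma}\label{grow}
If $\a^2<8\pi$, then $\limsup y(\ell)>0$. If $\a=0$, then $\limsup y(\ell)=1$.
\end{lemma}

If $\a>0$, then $y(\ell)\le\mu(\cos b)\to0$ by Lemma \ref{gff}. So the first statement implies Lemma \ref{gap}.

\begin{proof}
Suppose that $\a^2<8\pi$ and $y(\ell)\to0$. Choose $\kappa$ with $\a^2+1/\kappa<8\pi$. Weaken $Q_{K\ell}$, and write each Gaussian factor as a Fourier integral. This introduces a real flow $J$ through the sides of the blocks, with weight
\[
w(J)=e^{-\|J\|^2/2\kappa}\prod_i\chi\Big(\sum_eJ_{i,e}\,a_{i,e}\Big),
\]
where the norm is over the inner sides. Summing over the shifts of block $i$ forces its charge $\sum_eJ_{i,e}$ to be an integer. We get $y(K\ell)\ge\mathcal N/\mathcal D$. Here $\mathcal N$ and $\mathcal D$ are the integrals of $w$ over such flows, with $J=1/4K$ and $J=0$, respectively, on the outer sides.

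Take any subsequence along which all $\chi(kb)$, $k\in\Z$, converge. Let $H$ be the set of $k$ with a positive limit. By Lemma \ref{gin}b, $H$ is a subgroup, and the factor of a block with charge outside $H$ tends to zero. By assumption $1\notin H$. Let $\mathcal D_H$ be the part of $\mathcal D$ with all charges in $H$. It is bounded below by Lemma \ref{gin}b, and dominated convergence gives $\mathcal D_H/\mathcal D\to1$.

For a block $i$ in the central quarter, there is a unit flow $J^i$ from $i$, leaving uniformly through the outer sides, with $\|J^i\|^2\le\frac1{2\pi}\ln K+C$. By Lemma \ref{gin}b,
\[
w(J^i+J)+w(J^i-J)\ge2w(J^i)w(J).
\]
If $J$ has charges in $H$, then $i$ can be read from the charges of $J^i+J$. Therefore $\mathcal N\ge\mathcal D_H\sum_iw(J^i)$.

In a neutral block, $\sum_eJ_ea_e=(g,\nabla\f)$, where $g$ interpolates linearly between opposite sides. By Lemma \ref{upper}, its variance is at most $(\a^2+o(1))\frac12\sum_eJ_e^2$. For the charged block, consider $\ln\chi(b+X)+\frac12\Var X$, with $X$ a neutral combination of the $a_e$. This function is convex by Lemma \ref{gin}b and invariant under rotations, so it is smallest at $X=0$. Hence
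\[
w(J^i)\ge c\,y(\ell)\,K^{-(\a^2+1/\kappa+o(1))/4\pi},
\]
with $c$ independent of $K$. There are of order $K^2$ choices of $i$. So, for a fixed large $K$, $y(K\ell)\ge y(\ell)$ for all large $\ell$. This contradicts $0<y(\ell)\to0$.

Now let $\a=0$. Take a subsequence along which $b$ modulo $2\pi$ converges to a law with positive first Fourier coefficient. All its coefficients are non-negative. Its convolution $\varrho$ with the standard Gaussian therefore has a unique maximum, at $0$.

In $Q_{K\ell}$, all differences of side averages tend to zero in probability, by Lemma \ref{upper}. Let $\bar b$ be the mean of the $b_i$ over the blocks. Up to $o(1)$, $y(K\ell)$ equals $\chi(\bar b)$ after adding the constraint
\[
e^{-\frac12\sum_i(b_i-\bar b)^2}\ \propto\ \int ds\prod_ie^{-(b_i-s)^2/2}.
\]
Now remove the edges between the blocks. In the limit, $s$ modulo $2\pi$ has density proportional to $\varrho(s)^{K^2}$, and $s-\bar b$ has variance $K^{-2}$. So $\chi(\bar b)\to1$ as $K\to\infty$.
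\end{proof}

\subsection{Bounded Susceptibility}
\begin{lemma}\label{susc}
Let $\a=0$. On large tori of bounded aspect ratio, $1-\chi(f)\le C\|f\|_2^2$ for every $f$ of integer charge. In particular $\Var\f(f)\le C\|f\|_2^2$ for neutral $f$. Both bounds persist after adding pins.
\end{lemma}

\begin{proof}
Tile a maximal rectangle of the torus by blocks of a fixed side $\ell$. By \eqref{dom}, at a cost $C\|f\|^2$ we may replace $\f(f)$ by $\sum_if_ib_i$, where $f_i$ is the charge of the sites nearest to block $i$. We may also assume $\|f\|$ small. Cut out the rectangle and weaken it.

In block $i$ write $\f=2\pi n_i+\psi_i$, with $b(\psi_i)\in[-\pi,\pi)$. Before the blocks are coupled, the $\psi_i$ are independent and symmetric. Write the factor of the bond $ij$ as $1_{n_i=n_j}+r_{ij}$. Choose $\kappa$ large, and then $\ell$ large with $y(\ell)$ close to one. The side averages of $\psi_i$ are then small in probability, with uniform Gaussian tails. So the sum of $(1+k^2)|r_{ij}|$ over $k=n_i-n_j$ has $L^4$ norm at most $\e$, with $\e$ as small as we wish.

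Expand in the $r_{ij}$. Group the selected bonds into polymers $\gamma$, two bonds being connected if they share a block or a corner. The increments on each polymer are curl-free by themselves. They define a height function $n^\gamma$, which we normalize to vanish beyond distance $C|\gamma|$ from $\gamma$. Thus
\[
\chi\Big(\sum_if_ib_i\Big)=\prod_i\E\big[e^{if_ib(\psi_i)}\big]\cdot\frac{\Xi(1)}{\Xi(0)} ,
\]
where $\Xi(t)$ is the partition function of a hard-core polymer gas with activities
\[
\zeta_t(\gamma)=\sum_{n^\gamma}e^{2\pi it\sum_jf_jn^\gamma_j}\ \E\Big[\prod_{ij\in\gamma}r_{ij}\prod_{j\in\gamma}\frac{e^{itf_jb(\psi_j)}}{\E e^{itf_jb(\psi_j)}}\Big].
\]
Each block lies in at most four bonds. So H\"older's inequality gives, for $|t|\le1$ and $k=0,1,2$,
\[
|\partial_t^k\zeta_t(\gamma)|\le(C\e)^{|\gamma|}\Big(\sum_{\operatorname{dist}(j,\gamma)\le C|\gamma|}|f_j|\Big)^k .
\]
For small $\e$, the cluster expansion of $\ln\Xi$ converges, with weights exponentially small in the size of the cluster \cite{KoP}. Differentiating it twice gives $|\partial_t^2\ln\Xi|\le C\sum_if_i^2$. As $\Xi$ is even in $t$, the first bound follows. Apply it to $tf$ with $t\to0$ to get the second. Pins are covered by Lemma \ref{gin}a.
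\end{proof}

\subsection{Proof of Theorem \ref{doub} for $\a=0$}\label{s.pl}
Let $\nu$ be the gas on either torus $\L$. We first show that
\begin{equation}\label{plcut}
\tilde\nu(\text{no cluster has diameter}\ge N/5)\ge1-o(1).
\end{equation}
Let $\bar\f$ be the mean of $\f$, and $\mathcal E=\{|\L||\bar\f|\le AN\}$. Lemma \ref{susc} with $f=1/|\L|$ gives
\[
\tilde\nu(\mathcal E)\ge1-C/A^2,\qquad\tilde\nu(\mathcal E^c,\,|\bar\f|\le\pi)\le C/A^2 .
\]
Up to measure $o(1)$, $\max|\f|\le N$ on $\mathcal E$. Call the sum of $|\f_x|$ over a cluster its \emph{weight}. If $\mathcal E$ occurs together with a cluster of diameter at least $N/5$, one of three cases holds.

\emph{1) That cluster has weight at most $AN$.} Fix a site $x$. For $j=1,\dots,cN$, reveal the cluster of $x$ inside $B_j(x)$. For at least half of the $j$, its weight on $\partial B_j(x)$ must be at most $CA$. At such a step, by FKG, the neighboring sites in $\partial B_{j+1}(x)$ have conditional mean of $|\f|$ at most $C(A)$. By Jensen's inequality, all the outgoing edges then contain a zero with probability at least $c(A)$. Summing over $x$ and over $|\f_x|\le N$, this case has measure at most $CN^3e^{-c(A)N}$.

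\emph{2) The heaviest cluster has weight in $(AN,|\L|]$.} Flipping its sign preserves $\tilde\nu$ and maps this event into $\{\mathcal E^c,\,|\bar\f|\le\pi\}$. So the measure is at most $C/A^2$.

\emph{3) Some cluster has weight larger than $|\L|$.} It has at least $|\L|/N$ sites. Given a cluster with that many sites, the contribution $X'$ of the other sites to $\bar\f$ has variance at most $C/N$, by Lemma \ref{susc}. By \eqref{dom}, it is also sub-Gaussian with variance $C\ln N$.

For $j\ge1$, let $\lambda_j$ be the $\tilde\nu$-integral of the number of such clusters with weight in $[j|\L|,(j+1)|\L|)$. Given one of them, $|\bar\f|\le j+2$ with probability at least $1/2$. Their number is at most $|\L|^{-1}\sum_x|\f_x|$. Hence $\lambda_j\le Cj^2\sqrt{\ln N}$. On $\mathcal E$, such a cluster forces $|X'|\ge j/2$. So this case has measure at most
\[
\sum_{j\ge1}\lambda_j\min\{C/N,\ 2e^{-cj^2/\ln N}\}=o(1).
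\]
Letting $A\to\infty$ proves \eqref{plcut}.

The identity \eqref{glue} also holds at $m=0$, with $\tilde\nu(\d_{\mathcal L_0})=\nu(\Pi_{\mathcal L_0})$ in place of $\nu_m(\d_{\mathcal L_0})$. Let $\varpi$ be defined as there. By \eqref{plcut} and the same exploration, $\nu(\Pi_{\mathcal L_0})\ge(1-o(1))\varpi$. The mean of $\Pi_{\mathcal L_0}$ increases if we pin $\mathcal L_N$, and it increases further if we pin the columns $x_1=\pm N/4$.

Once a column is pinned and $\Pi_{\mathcal L_0}$ is added, the level of $\mathcal L_0$ has variance at most $C/N$, by Lemma \ref{susc}. So in the pinned measures the means of $\Pi_{\mathcal L_0}$ and $\d_{\mathcal L_0}$ have ratio $1+o(1)$. All three means in \eqref{glue} are therefore $(1+o(1))\varpi$, and $\ZZ_{2N,M}/\ZZ_{N,M}^2\to1$. \qed

\begin{thebibliography}{99}
\bibitem{AL} M. Avellaneda, F.-H. Lin, Compactness methods in the theory of homogenization, Comm. Pure Appl. Math. 40 (1987).
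\bibitem{BPR} R. Bauerschmidt, J. Park, P.-F. Rodriguez, The Discrete Gaussian model, I and II, Ann. Probab. 52 (2024).
\bibitem{Be} V. L. Berezinskii, Sov. Phys. JETP 32 (1971), 493.
\bibitem{CJK} G. Chinta, J. Jorgenson, A. Karlsson, Zeta functions, heat kernels, and spectral asymptotics on degenerating families of discrete tori, Nagoya Math. J. 198 (2010).
\bibitem{DH} J. Dimock, T. R. Hurd, Sine-Gordon revisited, Ann. Henri Poincar\'e 1 (2000).
\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers, I. Manolescu, preprint on the Gaussian free field limit of the six-vertex model (2026).
\bibitem{DD} B. Duplantier, F. David, Exact partition functions and correlation functions of multiple Hamiltonian walks on the Manhattan lattice, J. Stat. Phys. 51 (1988).
\bibitem{F1} P. Falco, Kosterlitz-Thouless transition line for the two dimensional Coulomb gas, Comm. Math. Phys. 312 (2012); numbering as in arXiv:1104.1974.
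\bibitem{F2} P. Falco, Critical exponents of the two dimensional Coulomb gas at the Berezinskii-Kosterlitz-Thouless transition, arXiv:1311.2237.
\bibitem{Fo1} P. J. Forrester, Finite-size corrections to the free energy of Coulomb systems with a periodic boundary condition, J. Stat. Phys. 63 (1991).
\bibitem{Fo2} P. J. Forrester, Particles in a magnetic field and plasma analogies: doubly periodic boundary conditions, J. Phys. A 39 (2006).
\bibitem{FP} J. Fr\"ohlich, Y. M. Park, Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems, Comm. Math. Phys. 59 (1978).
\bibitem{FS} J. Fr\"ohlich, T. Spencer, The Kosterlitz-Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, Comm. Math. Phys. 81 (1981).
\bibitem{Gi} J. Ginibre, General formulation of Griffiths' inequalities, Comm. Math. Phys. 16 (1970).
\bibitem{JMP} B. Jancovici, G. Manificat, C. Pisani, Coulomb systems seen as critical systems: finite-size effects in two dimensions, J. Stat. Phys. 76 (1994).
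\bibitem{KP} V. Kharash, R. Peled, The Fr\"ohlich-Spencer proof of the Berezinskii-Kosterlitz-Thouless transition, arXiv:1711.04720.
\bibitem{Ko} J. M. Kosterlitz, J. Phys. C 7 (1974), 1046.
\bibitem{KT} J. M. Kosterlitz, D. J. Thouless, J. Phys. C 6 (1973), 1181.
\bibitem{KoP} R. Koteck\'y, D. Preiss, Cluster expansion for abstract polymer models, Comm. Math. Phys. 103 (1986).
\bibitem{La} P. Lammers, A dichotomy theory for the height functions of the BKT transition, arXiv:2211.14365.
\bibitem{LO} P. Lammers, S. Ott, Delocalisation and absolute-value-FKG in the solid-on-solid model, Probab. Theory Related Fields 188 (2024).
\bibitem{Lu} T. Lupu, From loop clusters and random interlacements to the free field, Ann. Probab. 44 (2016).
\bibitem{MK} D. H. U. Marchetti, A. Klein, Power-law falloff in two-dimensional Coulomb gases at inverse temperature $\beta>8\pi$, J. Stat. Phys. 64 (1991).
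\bibitem{MMP} A. Messager, S. Miracle-Sol\'e, C. Pfister, Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model, Comm. Math. Phys. 58 (1978).
\bibitem{NK} D. R. Nelson, J. M. Kosterlitz, Universal jump in the superfluid density of two-dimensional superfluids, Phys. Rev. Lett. 39 (1977).
\bibitem{OA} OpenAI, BKT universality for height and planar spin fields, preprint (September 2026), github.com/openai/math.
\bibitem{RS} O. Regev, N. Stephens-Davidowitz, An inequality for Gaussians on lattices, SIAM J. Discrete Math. 31 (2017).
\bibitem{Ya} W.-S. Yang, Debye screening for two-dimensional Coulomb systems at high temperatures, J. Stat. Phys. 49 (1987).
\end{thebibliography}
\end{document}
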